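\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ent}{\mathcal H}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Doubly Exponential Lifetime of Order in the Two-Dimensional Random Field Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigorous bounds are obtained for the Metropolis dynamics of the two-dimensional random field Ising model at temperatures $T\le 1/2$ and weak disorder $\eta_0$. On arbitrarily large lattices, an ordered state keeps its magnetization for a time $\tau$ with $T\ln\tau\ge\exp(c\eta_0^{-4/3})$. This holds for uniform and for Gaussian fields, and for Gaussian fields the exponent $4/3$ is exact. A domain of size $L$ below the Imry--Ma length has a lifetime with $T\ln\tau$ proportional to $L$, up to a factor $e^{O(1/\eta_0)}$. After a quench, any power law for the domain growth must break down far below the Imry--Ma length. The results follow from an inequality between the autocorrelation function and the excess free energy, valid for every initial state.
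\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The random field Ising model (RFIM) is the simplest magnet in which quenched disorder competes directly with order. Imry and Ma \cite{im} argued in 1975 that arbitrarily weak fields destroy ferromagnetism in two dimensions. Bricmont and Kupiainen \cite{bk} proved that order survives in three dimensions, and Aizenman and Wehr \cite{aw} proved that it does not in two. For Gaussian fields the planar correlations are now known to decay exponentially \cite{dx,ahp}. Ding and Wirth \cite{dw} and Ding and Zhuang \cite{dz} then located the Imry--Ma length, beyond which order is lost, at about $\exp(\eta_0^{-4/3})$, where $\eta_0$ is the disorder strength. The Hamiltonian is
\begin{equation}
H=-\sum_{\langle ij\rangle}s_is_j-\sum_i\eta_is_i ,\qquad \eta_i=\eta_0g_i ,
\end{equation}
where $s_i=\pm1$ and the $g_i$ are independent.

The approach to equilibrium is much less well understood. Without fields, a domain shrinks under its surface tension in a time polynomial in its size \cite{gg}. With fields, its wall is pinned. Heuristic arguments of Villain \cite{vil}, Grinstein and Fernandez \cite{gf} and Bruinsma and Aeppli \cite{ba} give a barrier of order $\eta_0^2L$ for a domain of size $L$, and hence logarithmic growth. Sinha and Mandal \cite{sm} simulated the model with uniform fields at $T=0.5$. They reported power law growth with disorder-dependent exponents, and long range order at weak disorder. A crossover from such power laws to logarithmic growth has been seen numerically in \cite{corberi,ms}.

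Rigorous work on the relaxation of the RFIM has mainly concerned a fixed disorder strength and a growing volume \cite{eegp,han}. The slow modes there come from rare regions, as in other disordered magnets \cite{cmm}. Pinning has been proved for interface models among localized obstacles \cite{dds,bt}. These results do not say how long a magnetized sample stays magnetized as $\eta_0\to0$. The estimates of \cite{dz} and the finite speed of propagation give a lower bound that is singly exponential in $\eta_0^{-4/3}$. Those of \cite{dw} and a general bound on relaxation times give an upper bound that is doubly exponential.

The purpose of this work is to show that the doubly exponential bound is the true one, and to draw the consequences for domain growth. The mechanism is a supply of \emph{traps}, islands of size $R$ that keep their sign for a time $\exp(c\eta_0^2R/T)$ whatever happens outside. The obvious way to make a trap is to raise the field by about $1/R$ throughout the island. This has probability $\exp(-C\eta_0^{-2})$, which is negligible on the scale of the Imry--Ma length. We show that it suffices to raise the field in a shell of width $\eta_0R$ fitted to the wall of the island. The probability is then $\exp(-C\eta_0^{-1})$. Since $1<4/3$, such traps are abundant below the Imry--Ma length. A passing wall must leave them behind, and this costs free energy.

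Several ingredients are borrowed. The Peierls estimate follows \cite{dz} and rests on \cite{ls,tal,dw}. Perturbing the disorder in a tube around an optimal curve is familiar from first passage percolation \cite{dep}. The choice of a ring with few minus spins is the minimal section argument \cite{biv}. Coarsening is measured through the energy, as by Kohn and Otto \cite{ko}.

Section \ref{model} defines the quantities of interest and collects standard tools. Section \ref{rd} states and proves the results, and Section \ref{sc} summarizes them.

\section{The model and its dynamics}
\label{model}

The $g_i$ are either uniform on $[-1,1]$, as in \cite{sm}, or standard Gaussian. We assume that $\beta=1/T\ge2$ and that $\eta_0$ is below a small absolute constant. The system is an $L\times L$ square, with $L$ a power of two and with periodic or minus boundary conditions. Each spin attempts a flip at rate one, with the Metropolis or the heat-bath acceptance probability.

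The letters $c,C$ denote positive absolute constants, and $K$ denotes a factor $e^{C/\eta_0}$. All three may change from line to line. Put
\begin{equation}
r=\eta_0^{-2},\qquad b(t)=1+T\ln(1+t),\qquad L_*=\min(L,\xi),
\end{equation}
where $\xi$ is the largest power of two not exceeding $\exp(c_0\eta_0^{-4/3})$, and $c_0$ is fixed in Lemma \ref{peierls}. We often use $K\ll\xi\ll e^{cr}$.

Let $\E$ and $\Prob$ refer to both the fields and the dynamics. The order parameter, the spin-spin correlation function and the autocorrelation function are
\begin{equation}
m(t)=\frac1{L^2}\sum_i\E\, s_i(t),\quad
\psi_{ss}(l,t)=\frac1{L^2}\sum_i\E\, s_i(t)s_{i+l}(t),\quad
\mathcal A(t_w,t)=\frac1{L^2}\sum_i\E\, s_i(t_w)s_i(t),
\end{equation}
where $i+l$ is a horizontal shift on the periodic lattice. For given fields, let $P_t$ be the law at time $t$, $\mu$ the Gibbs measure and $\ent$ the relative entropy. The excess free energy per spin and the domain size are
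\begin{equation}
f(t)=\frac{T}{L^2}\,\E\,\ent(P_t|\mu),\qquad \ell(t)=\frac1{f(t)+1/L_*}.
\end{equation}
Thus $\ell$ is the usual inverse excess energy, cut off at $L_*$. It is nondecreasing in time.

We write $\mu_\Lambda^\pm$ for the Gibbs measures in $\Lambda$ with plus and minus boundary conditions, and $\mu(X)$ for an expectation. Paths use nearest neighbour steps, and distances use the maximum norm. For a square $Q$, the concentric square $k$ times as wide is $kQ$. The following facts are standard \cite{lig,mart,ds}.

(F1) The Gibbs measures and the dynamics are monotone. They increase stochastically when a field, a boundary spin or an initial spin is raised, or when spins are frozen at $+1$.

(F2) Changing every energy by at most $\Delta$ changes Gibbs probabilities by a factor of at most $e^{2\beta\Delta}$.

(F3) For any law $P$ and function $X$, $P(X)\le\ent(P|\mu)+\ln\mu(e^X)$.

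(F4) In a square of side $n$, the relaxation time is at most $e^{C\beta n}$ for all boundary conditions. The canonical path proof is uniform in the fields, because they cancel between a configuration and its complementary one. Let $Y$ be the maximum of $-\ln\mu(s)$ over configurations and boundary conditions, so that $\E Y^2\le C\beta^2n^4$. The total variation distance to equilibrium is at most $\exp(Y/2-te^{-C\beta n})$. Also $\ent(P|\mu)\le Ye^{C\beta n}\mathcal D(\sqrt{P/\mu})$, where $\mathcal D$ is the Dirichlet form.

We shall use the Markov property in the following form. Split the lattice into sets $Z$, $B$, $Z'$, with no bond between $Z$ and $Z'$. Call the band $B$ \emph{sealed} if no path of minus spins in $B$ joins a neighbour of $Z$ to a neighbour of $Z'$. Exchanging signs defines \emph{minus-sealed}.

\begin{lemma}
\label{shield}
Take any Gibbs measure, possibly with some frozen spins. Given that $B$ is sealed, the spins in $Z'$ dominate those of the measure in which $Z$ is frozen at $+1$. The same holds with signs and order reversed.
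\end{lemma}

\begin{proof}
Reveal the minus clusters of $B$ that are adjacent to $Z$, together with all sites of $B$ adjacent to them or to $Z$. This determines whether $B$ is sealed. If it is, the revealed plus sites separate $Z$ and these clusters from the remaining sites. Those sites have the Gibbs law with a plus boundary there, and (F1) applies.
\end{proof}

\section{Results and Discussions}
\label{rd}

We begin with the order parameter.

\begin{theorem}
\label{life}
Start from all spins up, and let $\tau$ be the first time at which $m(t)\le1/2$. For every $L$ and $t$,
\begin{equation}
m(t)\ge0.99-K\,b(t)/L_* .
\label{mbound}
\end{equation}
(a) If $L\ge\xi$, then $T\ln\tau\ge\exp(c\eta_0^{-4/3})$. For Gaussian fields and $L\ge\exp(C\eta_0^{-4/3})$,
\begin{equation}
\exp(c\eta_0^{-4/3})\le T\ln\tau\le\exp(C\eta_0^{-4/3}).
\end{equation}
(b) If $L\le\xi$ and the boundary is minus, then $L/K-1\le T\ln(1+\tau)\le CL$.
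\end{theorem}

By part (a), long range order at weak disorder is metastable with a doubly exponential lifetime, even on lattices far larger than the Imry--Ma length. Part (b) gives $T\ln\tau=L^{1+o(1)}$ for $\eta_0^{-1}\ll\ln L\le\ln\xi$. This is the barrier exponent predicted in \cite{vil,gf,ba}.

The next result says that a pattern with little excess free energy cannot rearrange.

\begin{theorem}
\label{aging}
For every initial law, which may depend on the fields, and all $0\le t_w\le t$,
\begin{equation}
\mathcal A(t_w,t)\ge0.99-K\,b(t)/\ell(t_w).
\end{equation}
\end{theorem}

Hence, if the autocorrelation has dropped to $1/2$ by time $t$, the domain size at time $t_w$ was at most $Kb(t)$. We now turn to the correlation function and the domain growth after a quench.

\begin{theorem}
\label{quench}
Take periodic boundary conditions and independent unbiased initial spins, and let $1\le t_w\le t$.

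(a) For all $l\ge1$, $\psi_{ss}(l,t)\ge0.99-C(l+r)/\ell(t)$. For $Ct_w\le l\le L/2$, $\psi_{ss}(l,t)\le0.01+Kb(t)/\ell(t_w)$.

(b) Either $\ell(t_w)\le Kb(t)$ or $\ell(t)\le Ct_w$.

(c) $\ell(t)\ge c\min\{b(t),L_*\}$.
\end{theorem}

Part (b) limits any power law. Let $\eta_0\le a\le1$, and take $t_w=\exp[C/(a\eta_0)]$ with $C$ large and $t=t_w^{2/a}$. If $\ell(t_w)\ge t_w^a$ and $\ell(t)\ge t^a$, both alternatives fail. So growth as $t^a$ must end by the time the domain size would reach $\exp[2C/(a\eta_0)]$. This is far below $\xi$ whenever $a\gg\eta_0^{1/3}$.

The rest of this section contains the proofs. We first obtain equilibrium estimates, then construct the traps, and finally count them.

\topic{Equilibrium below the Imry--Ma length}
Consider a square $\Lambda$ with plus or minus boundary. A bond is broken if its two spins differ. The duals of the broken bonds form connected components, called contours. A contour $\gamma$ is the edge boundary $\partial A_\gamma$ of a set $A_\gamma\subset\Lambda$, which has at most $|\gamma|^2/16$ sites and diameter less than $|\gamma|/2$.

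With plus boundary, $s_i$ is $-1$ to the number of contours with $i\in A_\gamma$. Define the \emph{phase} $\phi_i$ in the same way, counting only the \emph{long} contours, those with $|\gamma|\ge r$. Let $W$ be the total length of the long contours, and $X_Q$ the number of $i\in Q$ with $s_i\ne\phi_i$. Call $\Lambda$ \emph{good} if, for both signs and all $A\subset\Lambda$,
\begin{equation}
\mu_\Lambda^\pm(\text{all bonds of $\partial A$ are broken})\le e^{-1.9\beta|\partial A|}.
\label{good}
\end{equation}

\begin{lemma}
\label{peierls}
If $c_0$ is small, a square of side at most $\xi$ is good with probability at least $1-e^{-cr}$. In such a good square the following hold.

(i) For $n\ge r$, the $\mu_\Lambda^\pm$-probability of a contour of length at least $n$ is at most $e^{-\beta n}$. The same bounds the $\mu^+_\Lambda$-probability of a minus path of diameter at least $n/2$.

(ii) $\mu_\Lambda^+(e^{\beta W})\le e$.

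(iii) $\mu_\Lambda^+(e^{\beta X_Q/r})\le e^{\alpha\beta|Q|/r}$ for all $Q\subset\Lambda$, where $\alpha=5\times10^{-5}$.
\end{lemma}

\begin{proof}
Let $\mathcal Z(\eta)$ be the partition function, and let $\eta^A$ be the field reversed on $A$. Reversing spins and fields on $A$ bounds the left side of (\ref{good}) by $e^{-2\beta|\partial A|}\mathcal Z(\eta^A)/\mathcal Z(\eta)$. Put $\Delta_A=(2\beta\eta_0)^{-1}\ln[\mathcal Z(\eta^A)/\mathcal Z(\eta)]$.

As a function of the $g_i$ in the symmetric difference $A\triangle A'$, the increment $\Delta_A-\Delta_{A'}$ is odd and has partial derivatives bounded by one. Gaussian concentration, or the bounded differences inequality for uniform fields, gives
\[
\Prob(|\Delta_A-\Delta_{A'}|\ge u)\le2\exp(-u^2/2|A\triangle A'|).
\]
Let $z_i$ be independent standard Gaussians. Talagrand's comparison theorem (Theorems 2.2.27 and 2.4.1 of \cite{tal}) states that a process with these increments satisfies
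\[
\max_{|\partial A|\le k}|\Delta_A|\le C\Big(\E\max_{|\partial A|\le k}\sum_{i\in A}z_i+uk\Big)
\]
with probability at least $1-Ce^{-u^2}$. Here $k$ bounds the diameter of the index set in the metric $|A\triangle A'|^{1/2}$.

By Sec.~2.4 of \cite{dw}, the maximum of $|\sum_Az_i|/|\partial A|$ over connected subsets of a square of side $\xi$ has mean at most $C(\ln\xi)^{3/4}$. This extends to all subsets, since the sum and the boundary length are additive over components. Take $u=c/\eta_0$ and let $k$ run over the powers of two up to $8\xi^2$. For small $c_0$ and $c$ we get $|\Delta_A|\le|\partial A|/(20\eta_0)$ for all $A$, except with probability $e^{-cr}$. This proves (\ref{good}).

A contour has an Euler circuit. Hence at most $C\xi^23^n$ contours have length $n$, and at most $(n/6)3^n$ of these have a given site in $A_\gamma$. Summing (\ref{good}) gives (i), since a minus path lies within one set $A_\gamma$. A family of disjoint contours is also of the form $\partial A$. For $x(\gamma)\ge0$, expanding the product over contours therefore gives
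\[
\mu_\Lambda^+\Big(\exp\sum_{\gamma\ \rm present}x(\gamma)\Big)\le\exp\sum_\gamma\big(e^{x(\gamma)}-1\big)e^{-1.9\beta|\gamma|}.
\]
For (ii), take $x=\beta|\gamma|$ on long contours and zero on the others, and use $3e^{-0.9\beta}<1/2$. For (iii), take $x=\beta|A_\gamma\cap Q|/r\le\beta|\gamma|/16$ on short contours and zero on the others. Then use $e^x-1\le xe^x$ and $\sum_{n=4,6,\dots}(n/6)(3e^{-3.6})^n<\alpha$.
\end{proof}

Call a square \emph{clean} if its fraction of minus spins is at most $10^{-4}$, and \emph{dirty} if the fraction exceeds $4\times10^{-3}$. By (i), (iii) and Markov's inequality, in a good $\Lambda$,
\begin{equation}
\mu_\Lambda^+(Q\text{ is not clean})\le e^{-cr}\qquad\text{if }|Q|\ge r^2.
\label{clean}
\end{equation}

We shall raise the fields by multiples of $\theta_i=\theta(g_i)$. Here $\theta=1$ for Gaussian fields, and $\theta(g)=\min\{1,10^4(1-|g|)\}$ for uniform fields. Call a square \emph{regular} if $\theta_i<1$ on at most a fraction $10^{-3}$ of its sites. For a square $Q$ of side $k$, let $F_Q$ be the event that $3Q$ contains a minus path of diameter at least $k/4$.

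\begin{lemma}
\label{tilt}
Let $k\ge2r$, and let $5Q$ be regular and contained in a good square of side at most $\xi$. Let $\rho_0$ be a Gibbs measure in which the spins of $5Q$ are free and have fields at least $\eta_i$. Obtain $\rho_1$ by adding $\delta\theta_i\ge0$ to the fields in $5Q$. Then
\[
\rho_1(F_Q)\le\frac{e^{-\beta\delta k^2/8}}{\rho_0(5Q\text{ is clean})}+e^{-\beta k/20}.
\]
\end{lemma}

\begin{proof}
The density $\rho_1/\rho_0$ is proportional to $\exp(-2\beta\delta\sum\theta_i)$, summed over the minus sites of $5Q$. The sum is at least $3\times10^{-3}\cdot25k^2$ on dirty configurations and at most $10^{-4}\cdot25k^2$ on clean ones. So the first term bounds $\rho_1(5Q\text{ is dirty})$.

If $5Q$ is not dirty, one of the $k$ concentric rings of $5Q\setminus3Q$ has at most $k/10$ minus spins. Condition on the spins of a given ring with this property. By (F2), turning them to plus changes probabilities inside the ring by a factor of at most $e^{0.4\beta k}$. With a plus ring, $F_Q$ has probability at most $e^{-\beta k/2}$, by (F1) and Lemma \ref{peierls}(i). Summing over the rings gives $ke^{-\beta k/10}\le e^{-\beta k/20}$.
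\end{proof}

\topic{Traps}
Let $Q$ be a square whose side $R$ is a power of two with $r^2\le R\le\xi/8$, and put $\lambda=\beta R/r$. We call $8Q\setminus6Q$ the outer band and $6Q\setminus\frac12Q$ the inner band. Run the dynamics in $6Q$ with minus boundary from a configuration $s$. Let $u_t(s)$ be the probability that the inner band is not sealed at time $t$. The square $8Q$ is a \emph{plus trap} if
\begin{equation}
\mu^+_{8Q}(u_t)\le(1+t)e^{-3\lambda}\qquad\text{for all }t\ge0.
\label{trap}
\end{equation}
This is a property of the fields in $8Q$. Minus traps are defined by symmetry.

\begin{proposition}
\label{traps}
The square $8Q$ is a plus trap with probability at least $1/K$.
\end{proposition}

\begin{proof}
Let $N$ be the power of two with $1\le N\eta_0<2$. Divide $8Q$ into \emph{cells} of side $w=R/N$, and put $\delta=10^3/R$. With probability at least $1/2$, the squares $8Q$ and $5Q$ are good, $5Q$ is regular, and $5q$ is regular for every cell $q\subset5Q$. We consider only such fields.

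\emph{Step 1: a droplet held by an auxiliary field.}
Let $\rho$ be the Gibbs measure in $5Q$ with minus boundary and fields $\eta_i+\delta\theta_i$. By (F1), (F2) and (\ref{clean}), $\mu^-_{5Q}(5Q\text{ is clean})\ge e^{-80\beta R}/2$. Lemma \ref{tilt} then gives
\[
\rho(F_Q)\le2e^{-45\beta R}+e^{-\beta R/20}.
\]
Also $\rho\le\exp(5\times10^4\beta R)\,\mu_{5Q}^-$ by (F2). By Lemma \ref{peierls}(i), a contour longer than $10^5R$ has $\rho$-probability at most $e^{-\beta R}$.

Remove the exterior of $5Q$ and all sites joined to it by minus paths. If $F_Q$ fails, no site of $Q$ is removed. Let $D$ be the remaining component that contains $Q$. Both $D$ and its complement are connected, so $\partial D$ is a single circuit of broken bonds.

Let $J$ be the union of the cells contained in $D$. Let $J_k$ be the union of the cells at distance more than $k$, counted in cells, from every cell outside $J$. Let $V$ be the union of the cells at distance at most one from a cell meeting $D$. Then $\frac12Q\subset J_6$ and $V\subset6Q$.

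If a cell $q$ lies in $J_3$, then $7q\subset D$, so the band $5Q\setminus5q$ is sealed. By Lemma \ref{shield} and (\ref{clean}), the $\rho$-probability that this band is sealed while $5q$ is not clean is at most $e^{-cr}$. There are at most $25N^2$ cells to consider. Hence the following event has $\rho$-probability at least $1/2$:
\begin{equation}
D\text{ exists},\qquad|\partial D|\le10^5R,\qquad5q\text{ is clean for all cells }q\subset J_3.
\label{event}
\end{equation}

\emph{Step 2: fixing the shape.}
On this event, record the cell containing the inner end of every $w$th bond of $\partial D$. There are at most $CN$ entries, and successive ones are equal or touch. So there are at most $e^{CN}$ possible records.

Label each cell as inside $D$, outside $D$, or mixed. The cells within distance three of a recorded cell admit at most $e^{CN}$ labellings. These determine all labels, since any other cell has the same label as its neighbours. Thus $(J,V)$ takes at most $e^{CN}$ values. The shell $U=V\setminus J_6$ consists of at most $CN$ cells, because each lies within a bounded number of cells of $\partial D$.

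By the pigeonhole principle there are a \emph{deterministic} pair $(J,V)$ and a set $\mathcal E$ of fields, with $\Prob(\mathcal E)\ge e^{-CN}$, such that the following holds. For fields in $\mathcal E$, the event (\ref{event}) occurs with this pair with $\rho$-probability at least $e^{-CN}$. We fix the pair and a field in $\mathcal E$.

When this pair occurs, $V\setminus J$ is minus-sealed. Indeed, a plus path starting next to $J$ stays in $D$, and $D$ is not adjacent to $V^c$. Let $\rho_V$ be the measure in $V$ with minus boundary and fields $\eta_i+\delta\theta_i$. Lemma \ref{shield} and (F1) give
\begin{equation}
\rho_V(5q\text{ is clean})\ge e^{-CN}\qquad\text{for all cells }q\subset J_3.
\label{seed}
\end{equation}

\emph{Step 3: a bottleneck.}
Remove the auxiliary field, and raise the field in the shell only:
\[
\tilde\eta_i=\eta_i+2\delta\theta_i\ \text{ on }U,\qquad\tilde\eta_i=\eta_i\ \text{ elsewhere}.
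\]
We show that $8Q$ is a trap for $\tilde\eta$. With these fields, let $\nu$ be the measure in $V$ with minus boundary, and $\nu^+$ the measure in $8Q$ with plus boundary.

Let $S_1,S_2,S_3$ be the events that the bands $J_3\setminus J_4$, $J_4\setminus J_5$, $J_5\setminus J_6$ are sealed. Let $F$ be the event that $J_3\setminus J_4$ contains a minus path of diameter at least $w/4$. A path across a band has diameter at least $w-1$. So $F^c\subset S_1$, and no single flip leads from $F^c$ out of $S_1$. With $\kappa=e^{-10\lambda}$, we claim
\begin{equation}
\nu(S_3^c|S_1)\le\kappa,\qquad\nu^+(S_2^c)\le\kappa,\qquad\nu(F|S_3)\le\kappa.
\label{three}
\end{equation}
Given $S_1$, the spins in $J_4$ dominate $\mu_{8Q}^+$ with the original fields, by Lemma \ref{shield} and $\tilde\eta\ge\eta$. The measure $\nu^+$ dominates it too. The first two bounds therefore follow from Lemma \ref{peierls}(i).

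Given $S_3$, the spins outside $J_5$ dominate the measure $\pi$ on $U$ with fields $\tilde\eta$, plus spins on $J_6$ and minus spins on $V^c$. Let $\rho_0$ be the same measure with fields $\eta_i+\delta\theta_i$. It dominates $\rho_V$. For a cell $q\subset J_3\setminus J_4$ we have $5q\subset U$, and $\pi$ dominates the measure obtained from $\rho_0$ by adding $\delta\theta_i$ on $5q$. Since $F$ implies $F_q$ for one of these cells, Lemma \ref{tilt} and (\ref{seed}) give
\[
\pi(F)\le CN\big(e^{CN-125\beta R/N^2}+e^{-\beta w/20}\big)\le\kappa .
\]
Here we used $125\beta R/N^2\ge31\lambda$, $\lambda\ge2r\gg N$ and $\beta w\gg\lambda$. This proves (\ref{three}).

By (\ref{three}), $\nu(S_1^c|S_3)\le\kappa$, the ratio $\nu(S_1)/\nu(S_3)$ lies in $[1/2,2]$, and $\nu(F|S_1)\le3\kappa$. Let $u(s)$ be the probability that the dynamics in $V$ with minus boundary, started from $s$, is outside $S_1$ at time $t$. If flips out of $S_1$ are suppressed, $\nu(\cdot|S_1)$ is stationary. Such flips can be attempted only from $F$, so
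\begin{equation}
\nu(u|S_1)\le3\kappa|V|t .
\label{exit}
\end{equation}

\emph{Step 4: changing the initial law.}
Let $\bar u$ be the Gibbs average of $u$ over the spins in $J_4$, given the others. It is a decreasing function of the spins in $V\setminus J_4$, and it is the same under $\nu$ and $\nu^+$. Since $S_1$ does not involve $J_4$, we have $\nu(\bar u|S_1)=\nu(u|S_1)$.

Let $\pi'$ be the measure on $V\setminus J_5$ with fields $\tilde\eta$, plus spins on $J_5$ and minus spins on $V^c$. By Lemma \ref{shield}, $\nu^+(\cdot|S_2)$ dominates $\pi'$ on $V\setminus J_4$. In turn $\pi'$ dominates $\nu(\cdot|S_3)$ there, because $S_3$ depends only on spins in $J_5$. Therefore
\[
\nu^+(u)=\nu^+(\bar u)\le\kappa+\pi'(\bar u)\le\kappa+\nu(\bar u|S_3)\le2\kappa+2\nu(u|S_1).
\]
By (\ref{exit}) and $|V|\le\xi^2$, this is at most $(1+t)e^{-3\lambda}$. The dynamics in $6Q$ dominates that in $V$, and $S_1$ seals the inner band. Hence $u_t\le u$, and (\ref{trap}) holds for $\tilde\eta$.

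\emph{Step 5: the probability of the raised field.}
The passage from $\eta$ to $\tilde\eta$ is the map $\Theta:g_i\mapsto g_i+a\theta(g_i)$ on $U$, with $a=2\delta/\eta_0\le C\eta_0^3$. It is an increasing bijection of the range of each $g_i$. If $p$ is the density of $g_i$, then $\Prob(\Theta\mathcal E)=\E[1_{\mathcal E}\mathcal J]$, where
\[
\mathcal J=\prod_{i\in U}\frac{p(g_i+a\theta_i)}{p(g_i)}\,\big(1+a\theta'(g_i)\big).
\]
The reciprocal of each factor has mean $e^{a^2}$ for Gaussian fields. For uniform fields the mean is $1+O(a^2)$, because $\theta'$ is bounded and has mean zero. The Cauchy--Schwarz inequality and $|U|\le CR^2/N$ give
\[
\Prob(\Theta\mathcal E)\ge\frac{\Prob(\mathcal E)^2}{\E[1/\mathcal J]}\ge\exp\Big(-CN-\frac{C}{N\eta_0^2}\Big)\ge e^{-C/\eta_0}.
\]
Every field in $\Theta\mathcal E$ makes $8Q$ a plus trap.
\end{proof}

The last display explains the choice of $N$. It balances the entropy of the shape against the cost of the field in the shell.

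\topic{Pinning by traps}
Divide the system into \emph{blocks} of side $L_*$. Define contours and phases in each block as if it had a plus boundary. Let $W$ and $X$ now denote the totals over all blocks. Let $\mu_\otimes$ be the product of the plus measures of the blocks. By (F2),
\begin{equation}
|\ln(\mu/\mu_\otimes)|\le C\beta L^2/L_* ,
\label{product}
\end{equation}
so $T\,\E\,\ent(P_t|\mu_\otimes)\le CL^2/\ell(t)$. Apply (F3) with $\mu_\otimes$ and Lemma \ref{peierls}(ii),(iii) to the good blocks. The other blocks contribute at most $4L^2e^{-cr}\le L^2/\xi$ on average. For any initial law we obtain
\begin{equation}
\E W(t)\le CL^2/\ell(t),\qquad\E X(t)\le\big(\alpha+Cr/\ell(t)\big)L^2 .
\label{walls}
\end{equation}

\begin{proposition}
\label{freeze}
For any initial law and $0\le t_w\le t$,
\[
\frac1{L^2}\sum_i\Prob\big(s_i(t_w)\ne s_i(t)\big)\le2\alpha+K\,b(t)/\ell(t_w).
\]
\end{proposition}

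\begin{proof}
Let $R$ be the smallest power of two with $R\ge r^2b(t)$. Then $1+t\le e^\lambda$ and $e^{-\lambda}\le1/\xi$. We use \emph{tiles} of side $R'=K_1R$, where $K_1\le e^{C/\eta_0}$ is a large power of two. If $R'>L_*$, the bound is trivial for large $K$. Otherwise divide the blocks into tiles. Each tile contains $(K_1/8)^2$ disjoint squares of side $8R$ with independent fields. By Proposition \ref{traps}, we can choose $K_1$ so that a tile contains traps of both signs except with probability $1/\xi$. In each such tile select one trap of each sign.

Let $\phi^R$ be the phase computed from the contours of length at least $R$. It differs from $s$ on at most $X+RW/16$ sites. Call a tile \emph{quiet} if no such contour of its block crosses a bond with an end in the tile. At most $CW/R$ tiles are not quiet. In a quiet tile $\phi^R$ is constant. A path of spins of the opposite sign lies within $A_\gamma$ for some $|\gamma|<R$, and so has diameter less than $R/2$.

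Suppose that a tile is quiet at both times and that its phase changes from plus to minus. Let $8Q$ be its plus trap. The outer band is sealed at time $t_w$, since no minus path is long enough to cross it. At time $t$, no circuit of broken bonds in $8Q$ surrounds $\frac12Q$, since it would have length at least $2R$. So a path of equal spins joins $\frac12Q$ to the outside of $6Q$. It is too long to be plus, so the inner band is not sealed.

We say that a trap \emph{fails} if its outer band is sealed at $t_w$ and its inner band is not sealed at $t$. By (F1), given the configuration at $t_w$, failure has probability at most
\[
v=1_{\{\text{outer band sealed}\}}\;u_{t-t_w}.
\]
This is a function of the spins in $8Q$ with values in $[0,1]$. By Lemma \ref{shield} and (\ref{trap}), its Gibbs mean is at most $e^{-2\lambda}$, whatever the spins outside $8Q$. The conditional mean of $e^{\lambda v}$ is therefore at most $1+e^{-\lambda}$. Integrating over the selected plus traps one at a time gives
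\[
\ln\mu\big(e^{\lambda\sum v}\big)\le(L/R')^2e^{-\lambda}.
\]
By (F3), the expected area of the tiles whose plus trap fails is at most
\[
\frac{R'^2}{\lambda}\Big[\beta L^2f(t_w)+\frac{L^2}{R'^2}e^{-\lambda}\Big]\le L^2\big[K_1^2Rr\,f(t_w)+1/\xi\big].
\]
The same holds for the minus traps.

If $s_i(t_w)\ne s_i(t)$, then either $s_i\ne\phi_i^R$ at one of the two times, or the tile of $i$ is not quiet at one of them, or it lacks a trap, or one of its selected traps fails. Add these contributions, using (\ref{walls}) and $\ell(t)\ge\ell(t_w)$. The total is at most $L^2[2\alpha+CK_1^2Rr/\ell(t_w)]$, and $R\le2r^2b(t)$.
\end{proof}

Theorem \ref{aging} is immediate from Proposition \ref{freeze}.

\begin{proof}[Proof of Theorem \ref{life}]
By (F1) it suffices to prove (\ref{mbound}) for the initial law $\mu_\otimes$. Then $1/\ell(0)\le C/L_*$ by (\ref{product}). The mean initial fraction of minus spins is at most $\alpha+e^{-cr}$, by Lemma \ref{peierls} and Jensen's inequality. Proposition \ref{freeze} with $t_w=0$ gives (\ref{mbound}). The lower bounds in (a) and (b) follow, since $\xi/K\ge\exp(c\eta_0^{-4/3})$.

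In case (b), Lemma \ref{peierls} shows in the same way that the mean equilibrium magnetization is at most $-0.99$. By (F4), the mean total variation distance to equilibrium is below $0.1$ at time $e^{C\beta L}$. This gives the upper bound in (b).

For Gaussian fields, Theorem 1.1 of \cite{dw} provides, at every temperature, a square of side $n\le\exp(C\eta_0^{-4/3})$ whose central spin has mean at most $0.1$ under the plus boundary condition. Centre such a square at a site $i$. By (F1), the dynamics of $s_i$ is dominated by the dynamics in this square with plus boundary. By (F4), $\E s_i(t)\le0.3$ at $t=e^{C\beta n}$. This gives the upper bound in (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{quench}]
(a) If $\phi_i\ne\phi_{i+l}$, the segment between the two sites crosses a long contour or a block boundary. By (\ref{walls}), this happens for a mean fraction of at most $Cl/\ell(t)$ of the sites. The bound on $X$ in (\ref{walls}) then gives the first inequality.

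Given the times of the flip attempts, $s_i(t_w)$ depends only on the sites reached from $i$ by chains of attempts going backwards in time. Such a chain reaches distance $n$ with probability at most $(4t_w)^n/n!$. When the dependence sets of two spins are disjoint, the spins are independent. They have mean zero, by the symmetry that reverses all initial spins and fields. Hence $\psi_{ss}(l,t_w)\le0.005$ for $Ct_w\le l\le L/2$. Proposition \ref{freeze} gives the second inequality.

(b) Suppose that both alternatives fail, with sufficiently large constants. Take $l$ to be the smallest integer allowed in the second inequality of (a). It is at most $L/2$, since $L\ge\ell(t)$. Also $\ell(t)\ge\ell(t_w)\ge K\gg r$. The first inequality gives $\psi_{ss}(l,t)>1/2$ and the second gives $\psi_{ss}(l,t)<1/2$, a contradiction.

(c) This is a quantitative form of Holley's free energy argument \cite{holley}. We have $f(0)\le C$ and $-d\ent(P_t|\mu)/dt\ge\mathcal D(\sqrt{P_t/\mu})$. So at some time $t'\le t$ the Dirichlet form has mean at most $C\beta L^2/t$.

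Divide the system into squares of side $n\le L/2$. Let $h_k$ be the relative entropy of square $k$ at time $t'$, conditional on the other spins and averaged over them. Entropy tensorizes over product measures. With (F2), this gives
\[
\ent(P_{t'}|\mu)\le\sum_kh_k+C\beta L^2/n .
\]
By (F4), $h_k\le Y_k$ and $h_k\le Y_ke^{C\beta n}\mathcal D_k$, where $\mathcal D_k$ is the part of the Dirichlet form due to flips in square $k$. Hence $h_k\le Y_k(e^{C\beta n}\mathcal D_k)^{1/2}$, and the Cauchy--Schwarz inequality gives
\[
f(t)\le f(t')\le C/n+e^{C\beta n}t^{-1/2}.
\]
Let $n$ be the largest power of two not exceeding $\min\{c\,b(t),L/2\}$, with $c$ small. The second term is then at most $C/n$, which proves (c). If there is no such $n$, the bound $f\le C$ suffices.
\end{proof}

\section{Summary and Conclusion}
\label{sc}

We have shown that long range order in the weakly disordered two-dimensional RFIM survives for a doubly exponential time. For Gaussian fields the lifetime satisfies $\ln(T\ln\tau)\asymp\eta_0^{-4/3}$. Below the Imry--Ma length, the barrier for removing a domain is linear in its size, up to a factor $e^{O(1/\eta_0)}$. After a quench the domain size grows at least logarithmically, and power laws such as those fitted in \cite{sm} can only be transient at weak disorder. The temperature range includes the value $T=0.5$ of those simulations. The admissible range of $\eta_0$ is not explicit, so we make no quantitative comparison with the data.

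Three points remain open. The factor $K=e^{C/\eta_0}$ is much larger than the predicted $\eta_0^{-2}$. The upper bound in Theorem \ref{life}(a) is proved only for Gaussian fields, because it relies on \cite{dw}. Finally, Theorem \ref{quench}(b) constrains pairs of times, and does not give $\ell(t)\le Kb(t)$ at every time after a quench. That bound would follow from Theorem \ref{aging} if the autocorrelation were shown to fall to $1/2$ between $t_w$ and a fixed power of $t_w$.

\end{document}
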